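\documentclass[10pt, oneside]{amsart}
\usepackage[text={5.58in,8.5in},centering,letterpaper]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\makeatletter
\newtheorem*{rep@theorem}{\rep@title}
\newcommand{\newreptheorem}[2]{\newenvironment{rep#1}[1]{\def\rep@title{#2 \ref{##1}}\begin{rep@theorem}}{\end{rep@theorem}}}
\makeatother
\newreptheorem{theorem}{Theorem}
\newreptheorem{corollary}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Hh}{\mathcal H}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\fs}{\mathfrak s}
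\newcommand{\ft}{\mathfrak t}
\newcommand{\fk}{\mathfrak k}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\spinc}{\mathrm{Spin}^c}

\begin{document}

\title[A simply connected 4--manifold with no perfect Morse function]{Trisections and a simply connected 4--manifold\\ with no perfect Morse function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed, simply connected, smooth 4--manifold for which every handle decomposition has a 1--handle or a 3--handle. This answers the second half of Problem~4.18 in Kirby's list. The obstruction is a parity argument in Heegaard Floer homology. It shows that a symplectic 4--manifold which is homeomorphic to $S^2\times S^2$ and has a perfect Morse function must be standard. The example is an exotic symplectic $S^2\times S^2$, obtained by closing up the complement of two nodal tori in a bielliptic surface. In every trisection of this manifold, at least two of the three sectors fail to be balls.
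\end{abstract}

\maketitle

\section{Outline}\label{sec:outline}

A trisection of a closed 4--manifold, in the sense of Gay and Kirby~\cite{GK}, is a symmetric form of a handle decomposition. A $(g;k_1,k_2,k_3)$--trisection gives a decomposition with $k_1$ 1--handles, $g-k_2$ 2--handles, and $k_3$ 3--handles. Each $k_i$ is therefore at least the rank of the fundamental group. Meier~\cite{Meier} used this bound to show that many trisections of spun 4--manifolds are minimal. He also conjectured a classification in genus three, and he singled out the case $k_i=0$ as the one his examples do not reach. For simply connected manifolds the bound says nothing, and the problem of improving it is much older than trisections.

\begin{question}[{\cite[Problem 4.18]{Kirby}}]\label{q:Kirby}
Can every closed, simply connected, smooth 4--manifold be built without 1--handles? Can it be built with neither 1--handles nor 3--handles?
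\end{question}

A decomposition of the second kind is the same as a \emph{perfect Morse function}, one whose critical points are counted by the Betti numbers. In dimensions six and higher, Smale~\cite{Smale} showed that the minimal handle numbers of a closed, simply connected manifold are the ones forced by its homology. Our main result is that this fails in dimension four.

\begin{theorem}\label{thm:main}
There is a closed, simply connected, smooth 4--manifold $X$ such that every handle decomposition of $X$ has a 1--handle or a 3--handle. The manifold $X$ is symplectic and homeomorphic to $S^2\times S^2$.
\end{theorem}

Much of the earlier work on Question~\ref{q:Kirby} has eliminated candidates. The Dolgachev surface $E(1)_{2,3}$, proposed by Harer, Kas, and Kirby, turned out to have a perfect Morse function~\cite{Akbulut}; see also~\cite{Yasui-elliptic}. So do many knot surgered elliptic surfaces~\cite{LY}, and irreducible manifolds of every signature~\cite{Baykur-handles}. Counterexamples with boundary are known~\cite{AY}. In the closed case, Hom and Lidman~\cite{HL} and Yasui~\cite{Yasui} found obstructions, but these concern manifolds that are not known to exist, such as positive definite symplectic manifolds with $b_2>1$. Theorem~\ref{thm:main} combines a new obstruction with a manifold to which it applies.

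\begin{theorem}\label{thm:obstruction}
Let $X$ be a closed symplectic 4--manifold that is homeomorphic to $S^2\times S^2$. If $X$ has a handle decomposition without 1--handles and 3--handles, then $X$ is diffeomorphic to $S^2\times S^2$.
\end{theorem}

Such an $X$ is a union of two knot traces, with framings $2$ and $-2$. We show that the cobordism map of the second trace has a kernel of the form $M\oplus M$, and that any map with this property annihilates the relative invariant of the first trace. Knot traces were studied through the mapping cone formula by Hayden, Mark, and Piccirillo~\cite{HMP}. The reflection symmetry of the cone is familiar from involutive Floer homology~\cite{HHSZ}, and the torsion orders that we use are close to Truong's truncated invariants~\cite{Truong}.

The smallest simply connected exotic manifolds of signature zero that we know of in the literature are Baykur's copies of $\#^3(S^2\times S^2)$ and $\#^3(\mathbb{CP}^2\#\CPb)$~\cite{Baykur-small}. Theorem~\ref{thm:obstruction} needs a smaller one, so we build it.

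\begin{theorem}\label{thm:example}
There is a closed symplectic 4--manifold that is homeomorphic, but not diffeomorphic, to $S^2\times S^2$.
\end{theorem}

Baykur showed that several natural candidates are aspherical~\cite{Baykur-fake}. As in~\cite{Baykur-small}, the way around this is to glue along a hypersurface that is not $\pi_1$--injective. Our starting piece is a quotient of a fiber of a sum map $E^3\to E$, of the kind considered by Dimca, Papadima, and Suciu~\cite{DPS}. We glue it to itself by a version with corners of the symplectic sum, in the spirit of~\cite{Gompf,Symington,FS}. We then kill the fundamental group with Luttinger surgeries, following the general strategy of~\cite{AP,BK}.

For trisections we obtain the following.

\begin{corollary}\label{coro:trisections}
Let $X$ be a symplectic 4--manifold that is homeomorphic, but not diffeomorphic, to $S^2\times S^2$. In every $(g;k_1,k_2,k_3)$--trisection of $X$, at least two of the $k_i$ are positive. In particular $g\geq 4$, and $g\geq5$ if the trisection is balanced.
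\end{corollary}

We do not settle the first half of Question~\ref{q:Kirby}: our manifold might have a decomposition with 3--handles but no 1--handles. Meier's genus three conjecture also remains open.

\subsection*{Organization}
Section~\ref{sec:back} collects the results we quote from Floer theory and symplectic topology. Section~\ref{sec:proofs} proves Theorem~\ref{thm:obstruction} and then, independently, Theorem~\ref{thm:example}. Section~\ref{sec:coro} contains the corollaries and some questions.

\section{Background}\label{sec:back}

\subsection{Floer homology of surgeries}\label{subsec:cone}

We use Heegaard Floer homology over $\F=\Z/2$, with the minus and infinity versions completed at $U$ as in~\cite[Section 2]{MO}. The composition law, duality, the degree formula, and the blow-up formula for cobordism maps are in~\cite{OS-four}. A 4--manifold with connected boundary is regarded as a cobordism from or to $S^3$ by removing a ball. Write
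$$\Tt=\HF^+(S^3)=\F[U,U^{-1}]/U\F[U].$$
Put $t_j=U^{-j}\in\Tt$, so that $t_j=0$ for $j<0$. Let $\Theta^-=U$ be the top generator of $\HF^-(S^3)$, and let $\delta\colon\HF^+\to\HF^-$ be the connecting map.

Let $K\subset S^3$ be an oriented knot and let $n=\pm2$. The \emph{trace} $X_n(K)$ is $B^4$ with an $n$--framed 2--handle attached along $K$. It has a unique spin structure, which induces a $\spinc$ structure $\ft$ on $S^3_n(K)$.

Let $\Cc=\mathit{CFK}^\infty(K)$, with its filtrations $i$ and $j$. Let $\iota\colon\Cc\to\Cc$ be the graded homotopy equivalence that exchanges the two filtrations. Set
$$A_s^\infty=B_s^\infty=\Cc,\qquad A_s^-=\Cc\{i<0,\ j<s\},\qquad B_s^-=\Cc\{i<0\},$$
and let $A_s^+$ and $B_s^+$ be the quotient complexes. In all three versions we have maps
$$v=\mathrm{id}\colon A_s\to B_s,\qquad h=U^s\iota\colon A_s\to B_{s+n}.$$
For a large odd integer $b$, let $\XX$ be the mapping cone of
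$$v+h\colon\bigoplus_{\substack{s\text{ odd}\\ -b\leq s\leq b}}A_s\longrightarrow\bigoplus_{\substack{s\text{ odd}\\ -b+n\leq s\leq b}}B_s .$$
The summands are shifted in grading so that $v+h$ is homogeneous.

\begin{theorem}[{Ozsv\'ath--Szab\'o~\cite{OS-int}, Manolescu--Ozsv\'ath~\cite[Theorem 1.1 and Section 14]{MO}}]\label{thm:cone}
There is an isomorphism $H_*(\XX^-)\cong\HF^-(S^3_n(K),\ft)$ of relatively graded modules. It sends the generator $\Theta_s$ of $H_*(B_s^-)$ to $F^-_{X_n(K),\fs}(\Theta^-)$, where $\langle c_1(\fs),\alpha\rangle=2s-n$. Here $\alpha$ is the generator of $H_2(X_n(K))$ determined by the orientation of $K$.
\end{theorem}

Both sides are homologies of finitely generated free complexes over a principal ideal domain. The isomorphism therefore comes from a chain homotopy equivalence, and it also identifies $\HF^\infty$, $\HF^+$, and $\delta$. We need three standard features of the cone.
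\begin{enumerate}
\item[(C1)] On homology, $v$ and $h$ are isomorphisms in the infinity version and surjections in the plus version.
\item[(C2)] The equivalences $U^s\iota\colon A_s\to A_{-s}$ interchange $v$ and $h$ up to homotopy. Hence the parts of $\XX$ on the two sides of the central summand $B_{n/2}$ are equivalent, preserving gradings.
\item[(C3)] The identity of $\Cc$ induces maps $q\colon A_s\to A_{s+2}$ with $vq=v$ and $hq=U^2h$. When $n=2$, this map raises the grading of $\XX$ by $2s$.
\end{enumerate}

\subsection{The mixed invariant when $b^+=1$}

Let $X$ be closed and simply connected, with $b^+(X)=1$. Let $\Gamma\in H_2(X)$ satisfy $\Gamma\cdot\Gamma=0$. Let $\fs$ be a $\spinc$ structure with $c_1(\fs)^2=2\chi(X)+3\sigma(X)$ and $\langle c_1(\fs),\Gamma\rangle\neq0$. Represent $\Gamma$ by a connected surface $\Sigma$. Since $\fs$ is not torsion on $\partial\nu\Sigma$, the map $\delta$ is an isomorphism there. Set
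$$z_\Sigma=\delta^{-1}F^-_{\nu\Sigma,\fs}(\Theta^-),$$
and let $\Phi(X,\Gamma,\fs)\in\F$ be the coefficient of $t_0$ in $F^+_{X\setminus\nu\Sigma,\fs}(z_\Sigma)$.

\begin{theorem}[Ozsv\'ath--Szab\'o]\label{thm:mixed}
\ 
\begin{enumerate}
\item $\Phi(X,\Gamma,\fs)$ does not depend on $\Sigma$.
\item If $g(\Sigma)\geq1$ and $|\langle c_1(\fs),\Gamma\rangle|>2g(\Sigma)-2$, then $\Phi(X,\Gamma,\fs)=0$.
\item If $\Gamma$ is the fiber class of a relatively minimal Lefschetz fibration $X\to S^2$ of genus at least two, and $\fk$ is the canonical $\spinc$ structure, then $\Phi(X,\Gamma,\fk)=1$.
\end{enumerate}
\end{theorem}

Part (1) is proved in~\cite[Section 2.4]{OS-symp}. Part (2) holds because $\HF^+(S^1\times\Sigma,\fs)=0$ by the adjunction inequality~\cite{OS-props}. For part (3), Theorems~5.2 and~5.3 of~\cite{OS-symp} say that $\HF^+(S^1\times\Sigma,\fk)\cong\F$, and that any relatively minimal Lefschetz fibration over the disk filling this 3--manifold maps its Floer group isomorphically to $\F t_0$. This applies to $X\setminus\nu\Sigma$. Applied to $\nu\Sigma$ and dualized, it shows that $z_\Sigma\neq0$.

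\subsection{Symplectic 4--manifolds}

Write $K_\omega=-c_1(X,\omega)$. We use the following results.
\begin{enumerate}
\item[(S1)] A minimal symplectic 4--manifold with $K_\omega\cdot[\omega]<0$ is rational or ruled~\cite{Liu}.
\item[(S2)] Suppose $(X,\omega)$ is minimal with $b^+=1$. Then every class of positive square that pairs positively with $[\omega]$ contains a symplectic form with canonical class $K_\omega$~\cite[Theorem 2]{LiLiu}.
\item[(S3)] If $[\omega]$ is integral and $d$ is large, there is a Lefschetz pencil whose fibers are symplectic and dual to $d[\omega]$~\cite{Donaldson}.
\item[(S4)] Luttinger surgery along a Lagrangian torus produces a symplectic manifold with the same $\chi$ and $\sigma$~\cite{ADK}. It preserves Kodaira dimension~\cite{HoLi}, so it preserves the property of being neither rational nor ruled.
\end{enumerate}

\section{Proof of main theorems}\label{sec:proofs}

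\subsection{Even functionals}

Let $\Hh$ be a graded $\F[U]$--module that is finite dimensional in each degree. A homogeneous $\F[U]$--linear surjection $f\colon\Hh\to\Tt$ is \emph{even} if its kernel is isomorphic, as a graded module, to one of the form $M\oplus M$.

\begin{lemma}\label{lem:parity}
Fix a degree and an integer $m\geq0$. Let $N\subset\Hh$ be the space of elements of that degree which are killed by $U^m$. An even functional is nonzero on $N$ if and only if $\dim N$ is odd. In particular, the answer is the same for all even functionals.
\end{lemma}

\begin{proof}
If $f$ is even, then $N\cap\ker f$ has even dimension. Also $f(N)$ has dimension at most one.
\end{proof}

\begin{lemma}\label{lem:trace}
Let $J$ be a knot and let $Y=-\partial X_{-2}(J)$. The map $f\colon\HF^+(Y,\ft)\to\Tt$ induced by $X_{-2}(J)$ with its spin structure is even.
\end{lemma}

\begin{proof}
The map $f$ is the graded dual of the cobordism map $e\colon\HF^-(S^3)\to\HF^-(-Y,\ft)$. The trace is negative definite with $b_1=0$, so it induces an isomorphism on $\HF^\infty$~\cite{OS-graded}. Hence $e$ is injective and $f$ is surjective.

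By Theorem~\ref{thm:cone} with $n=-2$, the map $e$ is induced by the inclusion $B_{-1}^-\subset\XX^-$. So its cokernel is $H_*(\XX^-/B^-_{-1})$. This quotient complex is the direct sum of the parts on the two sides of $B_{-1}$, and these are equivalent by (C2). The kernel of $f$ is dual to this cokernel.
\end{proof}

Now let $W=X_2(K)$, $Y=\partial W$, and $\Hh=\HF^+(Y,\ft)$. By (C1), the map $v+h$ is surjective on the homology of the plus complexes. Therefore
\begin{equation}\label{eq:kernel}
\Hh=\Bigl\{a=(a_s)\in\bigoplus H_*(A_s^+)\ :\ v(a_s)=h(a_{s-2})\text{ for }-b+2\leq s\leq b\Bigr\}.
\end{equation}
Define $f_0\colon\Hh\to\Tt$ by $f_0(a)=v(a_1)=h(a_{-1})$. It is surjective by (C1). Its kernel is the direct sum of the elements supported on $s\geq1$ and the elements supported on $s\leq-1$. So $f_0$ is even by (C2).

Let $\tau_j\in\Hh$, for $j\in\Z$, be the images of the nonzero homogeneous elements of $\HF^\infty(Y,\ft)$. Index them so that $U\tau_j=\tau_{j-1}$ and $f_0(\tau_j)=t_j$. Let $\Hh_j$ be the part of $\Hh$ in the degree of $\tau_j$. For large $j$ it is spanned by $\tau_j$. By Lemma~\ref{lem:parity}, every even functional $f$ is nonzero in the same degrees as $f_0$. It follows that $f(\Hh_j)=\F t_j$ and $f(\tau_j)=t_j$.

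\begin{proposition}\label{prop:key}
Let $\fs$ be a $\spinc$ structure on $W$ whose first Chern class takes the value $\pm4$ on a generator of $H_2(W)$. There is an element $y_0\in\Hh_0$ such that
$$\delta y_0=F^-_{W,\fs}(\Theta^-)$$
and $f(y_0)=0$ for every even functional $f\colon\Hh\to\Tt$.
\end{proposition}

\begin{proof}
Orient $K$ so that $F^-_{W,\fs}(\Theta^-)=\Theta_3$ in Theorem~\ref{thm:cone}.

\emph{A shift map.} For $a\in\ker f_0$, define $\Psi(a)$ by
$$\Psi(a)_s=0\quad(s\leq1),\qquad \Psi(a)_{s+2}=U^{s-1}q(a_s)\quad(1\leq s\leq b-2).$$
We check the equations in~\eqref{eq:kernel}. At $B_3$ we have $v(\Psi(a)_3)=v(a_1)=0$. For $s\geq3$, property (C3) gives
$$v(\Psi(a)_{s+2})=U^{s-1}v(a_s)=U^{s-1}h(a_{s-2})=h(\Psi(a)_s).$$
Thus $\Psi\colon\ker f_0\to\Hh$ is an $\F[U]$--linear map. By (C3) it raises degree by $2$. Since $f_0(\tau_{-1})=0$, we may set $y_0=\Psi(\tau_{-1})\in\Hh_0$.

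\emph{The boundary of $y_0$.} Lift $\tau_{-1}$ to the element $\xi=(\xi_s)$ of $\bigoplus H_*(A^\infty_s)$ that satisfies the equations in~\eqref{eq:kernel} and has $v(\xi_1)=U$. Apply the formula for $\Psi$ to $\xi$. The computation above shows that $(v+h)\Psi(\xi)$ vanishes except in $B_3$, where it equals $U=\Theta_3$.

Represent $\Psi(\xi)$ by cycles and add a suitable chain in $\bigoplus B_s^\infty$. This gives a chain in $\XX^\infty$ whose boundary is a cycle of $B_3^-$ representing $\Theta_3$. The image of this chain in $\XX^+$ represents $y_0$. Hence $\delta y_0=\Theta_3$.

\emph{Vanishing.} For $j\geq0$, let $m_j\geq1$ be the least $m$ for which some $r\in\Hh_j$ has $f_0(r)=t_j$ and $U^mr=0$. Choose such an element $r_j$ for $m=m_j$. Then $r_j=\tau_j$ for large $j$. The element $Ur_{j+1}$ is a candidate for $r_j$, so $m_j\leq m_{j+1}-1$. Put $r_{-1}=0$ and
$$d_j=Ur_{j+1}+r_j\in\Hh_j\qquad(j\geq-1).$$
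Then $d_j\in\ker f_0$ and $U^{m_{j+1}-1}d_j=0$. Moreover $d_j=0$ for large $j$, and the following sum telescopes:
\begin{equation}\label{eq:telescope}
\sum_{j\geq-1}U^{j+1}d_j=\tau_{-1}.
\end{equation}

The element $\Psi(d_j)$ lies in $\Hh_{j+1}$ and is killed by $U^{m_{j+1}-1}$. By the definition of $m_{j+1}$, the functional $f_0$ vanishes on all such elements. By Lemma~\ref{lem:parity}, so does every even $f$. Applying $f\circ\Psi$ to~\eqref{eq:telescope} gives $f(y_0)=0$.
\end{proof}

\subsection{Unions of two knot traces}

\begin{reptheorem}{thm:obstruction}
Let $X$ be a closed symplectic 4--manifold that is homeomorphic to $S^2\times S^2$. If $X$ has a handle decomposition without 1--handles and 3--handles, then $X$ is diffeomorphic to $S^2\times S^2$.
\end{reptheorem}

\begin{proof}
Suppose that $X$ has such a decomposition but is not diffeomorphic to $S^2\times S^2$. We identify $H_2(X)$ with $H^2(X)$.

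\emph{A Lefschetz fibration.} The intersection form is even, so $X$ is minimal. Since $K_\omega^2=2\chi+3\sigma=8$, we have $K_\omega=2\alpha$ for a primitive class $\alpha$ of square $2$. Two classes of positive square cannot be orthogonal when $b^+=1$, so (S1) gives $\alpha\cdot[\omega]>0$. By (S2) we may assume that $[\omega]=\alpha$.

By (S3) there is a Lefschetz pencil with fiber class $d\alpha$ for a large even integer $d$. No fiber is reducible. Indeed, a component $C$ of a reducible fiber would satisfy $d\alpha\cdot C=C\cdot C+1$, where the left side is even and the right side is odd. Blowing up the $2d^2$ base points gives a relatively minimal Lefschetz fibration on $\widetilde X=X\#2d^2\,\CPb$. Its fiber class and canonical $\spinc$ structure satisfy
$$\Gamma=d\alpha-\sum E_i,\qquad c_1(\fk)=-2\alpha-\sum E_i,\qquad\langle c_1(\fk),\Gamma\rangle=-(2d^2+4d).$$
By Theorem~\ref{thm:mixed}(3),
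\begin{equation}\label{eq:nonzero}
\Phi(\widetilde X,\Gamma,\fk)=1.
\end{equation}

\emph{Two traces.} The decomposition of $X$ has exactly two 2--handles. After handle slides, the first one represents $\alpha$. Together with the 0--handle it forms a trace $W=X_2(K)$. The other 2--handle and the 4--handle, turned upside down, form a second trace $W'$. Its second homology is $\alpha^\perp$, which is generated by a class of square $-2$. So $W'=X_{-2}(J)$ for some knot $J$.

Write $Y=\partial W$ and $\widetilde X=\widetilde W\cup_YW'$, where $\widetilde W=W\#2d^2\,\CPb$. On $W'$ the structure $\fk$ is the spin structure. Since $X$ is spin, it restricts to $\ft$ on $Y$. On $W$ we have $\langle c_1(\fk),\alpha\rangle=-4$. Let $f\colon\Hh\to\Tt$ be the map induced by $W'$. It is even by Lemma~\ref{lem:trace}. It raises the absolute degree by $1/4$, so $\Hh_0$ lies in degree $-1/4$.

\emph{The relative invariant.} Represent $\Gamma$ by a connected surface $\Sigma\subset\widetilde W$. Let $y$ be the component in $\Hh_0$ of $F^+_{\widetilde W\setminus\nu\Sigma,\fk}(z_\Sigma)$. The composition law and~\eqref{eq:nonzero} give
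\begin{equation}\label{eq:fy}
f(y)=t_0.
\end{equation}

Next we compute $\delta y$. The image of $H_2(\partial\nu\Sigma)$ in $H_2(\widetilde W)$ is isotropic and contains the primitive class $\Gamma$. Since $b^+=1$, it is generated by $\Gamma$. By naturality of $\delta$ and the composition law,
$$\delta F^+_{\widetilde W\setminus\nu\Sigma,\fk}(z_\Sigma)=\sum_{n\in\Z}F^-_{\widetilde W,\fk+n\Gamma}(\Theta^-).$$
The terms lie in distinct degrees, because $\langle c_1(\fk),\Gamma\rangle\neq0$. By the blow-up formula, the term $n=0$ is $F^-_{W,\fk}(\Theta^-)$. It has degree $-2+3/4$, which is the degree of $\delta\Hh_0$. Therefore $\delta y=F^-_{W,\fk}(\Theta^-)$.

The kernel of $\delta$ on $\Hh_0$ is $\F\tau_0$. With $y_0$ as in Proposition~\ref{prop:key}, we conclude that $y=y_0+\epsilon\tau_0$ for some $\epsilon\in\F$. Consequently
\begin{equation}\label{eq:all}
\text{every even functional takes the value $\epsilon t_0$ on $y$.}
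\end{equation}

\emph{The double.} Replace $W'$ by $-W$, which is the $(-2)$--trace of the mirror of $K$. The resulting map $f'\colon\Hh\to\Tt$ is again even. The element $y$ depends only on $\widetilde W$. So $f'(y)$ computes the invariant $\Phi$ of $\widetilde W\cup_Y(-W)$, for the class $\Gamma$ and for the extension of $\fk|_{\widetilde W}$ by the spin structure on $-W$.

The double $W\cup_Y(-W)$ is diffeomorphic to $S^2\times S^2$~\cite[Corollary 5.1.6]{GS}. There $\alpha=\pm(1,1)$, so $d\alpha$ is represented by a surface of genus $(d-1)^2$. Blowing up $2d^2$ points on this surface represents $\Gamma$ by a surface of the same genus. Now
$$2(d-1)^2-2=2d^2-4d<2d^2+4d,$$
so $f'(y)=0$ by parts (1) and (2) of Theorem~\ref{thm:mixed}. By~\eqref{eq:all} we get $f(y)=0$, which contradicts~\eqref{eq:fy}.
\end{proof}

\subsection{A divisor complement}\label{subsec:P}

We turn to Theorem~\ref{thm:example}. The notation from here on is independent of the two previous subsections. Paths are composed from left to right.

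Let $\zeta=e^{2\pi i/3}$ and $E=\C/\Z[\zeta]$, with its flat area form $\omega_E$. Let $\varepsilon=1/(1-\zeta)$, and let $e$ be its image in $E$. Then $e\neq0$ and $\zeta e=e$. The three arcs
$$I_j=\{r\zeta^j\varepsilon:0\leq r\leq1\}\subset E\qquad(j\in\Z/3)$$
run from $0$ to $e$ and form a theta graph whose complement is a disk.

Fix a small $r_0>0$, and let $\Delta\subset E$ be the closed disk of radius $r_0|\varepsilon|$ about $0$. Choose a smooth function $\lambda$ with $\lambda=0$ on $[0,r_0]$, with $\lambda'>0$ beyond $r_0$, and with $\lambda(r)=r$ for $r\geq2r_0$. Define $\kappa\colon E\to E$ by $\kappa(r\varepsilon e^{i\theta})=\lambda(r)\varepsilon e^{i\theta}$ for $r\leq 2r_0$, and by the identity elsewhere. Thus $\kappa$ collapses $\Delta$ to $0$ and has positive Jacobian outside $\Delta$. Set
$$\Lambda(w)=\kappa(w_1)+\zeta\kappa(w_2)+\zeta^2\kappa(w_3),\qquad\widetilde Z=\Lambda^{-1}(e)\subset E^3.$$
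The cyclic permutation $R(w_1,w_2,w_3)=(w_3,w_1,w_2)$ satisfies $\Lambda\circ R=\zeta\Lambda$, so it preserves $\widetilde Z$. It acts freely there, because $\Lambda=0$ on the diagonal. Let $Z=\widetilde Z/\langle R\rangle$.

\begin{lemma}\label{lem:Z}
The product form $\Omega$ on $E^3$ makes $Z$ a closed symplectic 4--manifold. It is spin, its fundamental group is solvable, and $b_1(Z)=2$.
\end{lemma}

\begin{proof}
Write $\operatorname{Jac}$ for the Jacobian of $\kappa$. The terms of $\Lambda^*\omega_E$ that mix two factors vanish when wedged with $\Omega^2$. Hence
$$\Omega^2\wedge\Lambda^*\omega_E=2\bigl(\operatorname{Jac}(w_1)+\operatorname{Jac}(w_2)+\operatorname{Jac}(w_3)\bigr)\,\mathrm{vol}.$$
No point of $\widetilde Z$ has all three coordinates in $\Delta$, so this form is positive along $\widetilde Z$. Thus $e$ is a regular value, and $\Omega$ is symplectic on $\widetilde Z$.

The same argument applies when $\lambda(r)$ is replaced by $(1-t)\lambda(r)+tr$ for $0\leq t\leq1$. So $\widetilde Z$ is equivariantly isotopic to the abelian surface
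\begin{equation}\label{eq:linear}
w_1+\zeta w_2+\zeta^2w_3=e.
\end{equation}
Hence $\pi_1(Z)$ is an extension of $\Z/3$ by $\Z^4$. The $R$--invariant part of $H_1(\widetilde Z;\R)$ is the diagonal $\C\subset\C^3$, so $b_1(Z)=2$. Finally, a cover of odd degree is injective on mod $2$ cohomology, so $w_2(Z)=0$.
\end{proof}

The part of $\widetilde Z$ where $w_1\in\Delta$ is a symplectic product $\Delta\times C$, where $C$ is the torus
$$C=\{(w_2,w_3):\zeta\kappa(w_2)+\zeta^2\kappa(w_3)=e\}.$$
This torus contains a \emph{near} disk $\Delta\times\{e\}$ and a \emph{far} disk $\{e\}\times\Delta$. For $j\in\Z/3$, let $\gamma_j\subset C$ be the arc
$$\gamma_j=\{(r\zeta^j\varepsilon,\ r'\zeta^{j-1}\varepsilon):\ 0\leq r,r'\leq1,\ \lambda(r)+\lambda(r')=1\}.$$
It leaves the center of the near disk along $I_j$, and it arrives at the center of the far disk along $I_{j-1}$. The $\gamma_j$ form a theta graph in $C$ whose complement is a disk.

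Choose disjoint round disks $D,D'$ in the interior of $\Delta$ that miss the $I_j$. Join $0$ to them by radial segments $\rho,\rho'$. Place the disks so that the counterclockwise order at $0$ is
\begin{equation}\label{eq:order}
\rho,\ I_0,\ \rho',\ I_1,\ I_2 .
\end{equation}
Let $Q$ be $\Delta$ minus the interiors of $D$ and $D'$. Let $\widetilde P\subset\widetilde Z$ consist of the points with no coordinate in the interior of $D$ or $D'$, and put $P=\widetilde P/\langle R\rangle$. We have removed six copies of $D^2\times T^2$ from $\widetilde Z$, and they overlap in twelve copies of $D^2\times D^2$. So $\chi(\widetilde P)=12$ and
$$\chi(P)=4.$$

Let $C^\circ$ be $C$ minus the interiors of the near and far copies of $D$ and $D'$. Call its near boundary circles $u,u'$ and its far boundary circles $v,v'$, with primes corresponding to $D'$. The points of $P$ with $w_1,w_2\in\Delta$ form an embedded copy of $Q\times Q$.

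The natural map $Q\times C^\circ\to P$ is two-to-one over $Q\times Q$ and injective elsewhere. It sends the near sheet to $Q\times Q$ by $(w_1,w_2)$, and the far sheet by $(w_3,w_1)$. Thus $P$ has two boundary faces, $\partial D\times C^\circ$ and $\partial D'\times C^\circ$. It has four corner tori, all in $Q\times Q$, which we denote by $T_{DD}$, $T_{DD'}$, $T_{D'D}$, and $T_{D'D'}$.

As base point we use the contractible set $(\rho\cup\rho')\times(\rho\cup\rho')\subset Q\times Q$. Let $m_1,m_1'$ be the counterclockwise loops around $D,D'$ in the first factor of $Q\times Q$. Let $m_2,m_2'$ be the corresponding loops in the second factor. Let $g_j$ be the image of $\{0\}\times\gamma_j$, which is a based loop in $P$.

\begin{lemma}\label{lem:P}
The group $\pi_1(P)$ is generated by $g_0,g_1,g_2,m_1,m_1'$, and the following relations hold:
\begin{gather}
m_1,m_1'\text{ commute with }m_2,m_2',\label{eq:commute}\\
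m_2=g_j^{-1}m_1g_j,\qquad m_2'=g_j^{-1}m_1'g_j\qquad(j\in\Z/3),\label{eq:transport}\\
g_0g_1g_2=1.\label{eq:triangle}
\end{gather}
\end{lemma}

\begin{proof}
Relation~\eqref{eq:commute} holds in $Q\times Q$. For~\eqref{eq:transport}, slide a loop in the $w_1$--coordinate along $\gamma_j$. It starts in the first factor of $Q\times Q$ and ends in the second.

For~\eqref{eq:triangle}, consider the set
$$\{r\in[0,1]^3:\lambda(r_1)+\lambda(r_2)+\lambda(r_3)=1\}.$$
Each ray in the positive octant meets it exactly once, so it is a disk. The formula $w=(r_1\varepsilon,r_2\zeta^2\varepsilon,r_3\zeta\varepsilon)$ maps this disk into $\widetilde P$. Starting from $(0,0,e)$, its boundary runs through the edges $r_1=0$, $r_3=0$, and $r_2=0$. The first edge is $\{0\}\times\gamma_2$. The map $R$ carries the second to $\{0\}\times\gamma_0$, and $R^2$ carries the third to $\{0\}\times\gamma_1$. Hence $g_2g_0g_1=1$, which is equivalent to~\eqref{eq:triangle}.

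It remains to prove generation. Throughout the deformation in Lemma~\ref{lem:Z}, every point has a coordinate outside $\Delta$. So the hypersurfaces $w_k\in\partial D$ and $w_k\in\partial D'$, and their pairwise intersections, remain transversely cut out. Therefore $\widetilde P$ is diffeomorphic to the complement of a regular neighborhood of an ample divisor in the abelian surface~\eqref{eq:linear}.

By the Lefschetz theorem~\cite{AF}, $\partial\widetilde P$ is connected and $\pi_1(\partial\widetilde P)\to\pi_1(\widetilde P)$ is onto. The same is then true for $P$. Now $\partial P$ lies in the image of $Q\times C^\circ$. The fundamental group of this image is generated by $\pi_1(Q)$, $\pi_1(C^\circ)$, and $g_0$. Finally, $\pi_1(C^\circ)$ is generated by loops in the theta graph and loops around $u,u',v,v'$. All of these are words in the stated generators.
\end{proof}

\subsection{Closing up the boundary}

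Near $\partial D$ we use coordinates $z=(x,\theta)\in\R\times S^1$ with $\omega_E=dx\wedge d\theta$. Here $x=0$ on $\partial D$, we have $x\geq0$ on $Q$, and $\theta$ is the counterclockwise angle measured from the end of $\rho$. We do the same near $\partial D'$. This also gives collar coordinates at $u,u',v,v'$. Write
$$\bar z=(-1-x,-\theta).$$
The map $z\mapsto\bar z$ is an area-preserving involution of $\R\times S^1$.

Let $\mathcal B=[-1,0]\times S^1$. Form a surface $G$ by attaching $\mathcal B$ to $C^\circ$, using the coordinate $z$ at $u$ and the coordinate $\bar z$ at $u'$. Form $G'$ in the same way, with $v'$ in place of $u'$. We call these copies of $\mathcal B$ the \emph{bands}. Both surfaces have genus two, they have the same area, and
$$\partial G=v\cup v',\qquad\partial G'=v\cup u'.$$
Consider an orientation-preserving diffeomorphism $\phi\colon G\to G'$ that takes $v$ to $v$ and $v'$ to $u'$, by the identity in collar coordinates. By Moser's theorem we may isotope $\phi$, relative to smaller collars, so that it preserves area.

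Let $N=\mathcal B\times G$ with the product symplectic form. Its boundary consists of a top face $x=0$, a bottom face $x=-1$, and two sides $\mathcal B\times v$ and $\mathcal B\times v'$. We make three identifications.
\begin{itemize}
\item The part of the top face over $C^\circ$ is glued to $\partial D\times C^\circ$, using the coordinate $z$ at $\partial D$.
\item The part of the bottom face over $\phi^{-1}(C^\circ)$ is glued to $\partial D'\times C^\circ$, using the coordinate $\bar z$ at $\partial D'$ and the map $\phi$.
\item The side over $v$ is glued to the part of the top face over the band of $G$. The side over $v'$ is glued to the part of the bottom face over the preimage of the band of $G'$.
\end{itemize}
The last two gluings are specified by the following local models, which we call \emph{junctions}. Give $(\R\times S^1)^2$ the coordinates $(z_1,z_2)$ and the product form. Take a small neighborhood of
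$$\{x_1=0,\ -1\leq x_2\leq0\}\cong T^2\times[-1,0],$$
and divide it into four regions. The table says where each region lies, and it gives the coordinates there in $Q\times Q$ or in $N$. In the last entry, $N$ is identified with $\mathcal B\times G'$ by $\phi$.
$$
\begin{array}{l|l|l}
\text{region}&\text{first junction}&\text{second junction}\\ \hline
x_1\geq0,\ x_2\geq0&(z_1,z_2)\text{ near }T_{DD}&(z_1,z_2)\text{ near }T_{D'D}\\
x_1\geq0,\ x_2\leq-1&(z_1,\bar z_2)\text{ near }T_{DD'}&(\bar z_2,z_1)\text{ near }T_{D'D'}\\
x_1\geq0,\ -1\leq x_2\leq0&(z_2,z_1)\text{ near }\mathcal B\times v&(z_2,z_1)\text{ near }\mathcal B\times v'\\
x_1\leq0&(z_1,z_2)\text{ near the top band}&(\bar z_1,z_2)\text{ near the bottom band}
\end{array}
$$

These charts agree with the first two identifications. In the first junction, the walls $x_2=0$ and $x_2=-1$ are $\partial D\times C^\circ$ and $\partial D'\times C^\circ$, both near $v$. The wall $x_1=0$ meets $P$ in $\partial D\times C^\circ$, near $u$ and near $u'$. In the second junction, the wall $x_2=0$ is $\partial D\times C^\circ$ near $v'$, and the wall $x_2=-1$ is $\partial D'\times C^\circ$ near $u'$. The wall $x_1=0$ meets $P$ in $\partial D'\times C^\circ$, near $u$ and near $v'$.

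All the charts are symplectic, and together they cover every corner of $P$ and $N$. Away from the junctions we are gluing symplectic products along a face. So we obtain a closed symplectic manifold $X_\phi$, with $\chi(X_\phi)=\chi(P)=4$.

Given $\eta\in H^1(G,\partial G;\Z)$, represent it by a map $G\to S^1$ that is zero near $\partial G$. Cut $N$ along $x=-1/2$ and reglue, rotating the circle factor by this map. Call the result $X_{\phi,\eta}$.

For a simple closed curve $c$ in the interior of $G$ and $-1<x<0$, the torus $\{x\}\times S^1\times c\subset N$ is Lagrangian. Luttinger surgery on it in the direction of $c$ composes $\phi$ with a Dehn twist. Surgery in the direction of $S^1$ changes $\eta$ by the dual of $\pm c$. Tori at different values of $x$ are disjoint. Thus $X_{\phi,\eta}$ is symplectic, and it is obtained by Luttinger surgeries from $X_{\phi_0}$ whenever $\phi$ and $\phi_0$ differ by Dehn twists.

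Let $V$ be the complement in $X_{\phi,\eta}$ of the interior of a slightly shrunken copy of $N$. It does not depend on $\eta$. It retracts onto $P$ with the two copies of $T^2\times[-1,0]$ attached. The rest of the manifold is the product of $S^1$ with the handlebody $[-1,0]\times G$. It is attached to $V$ as five round 2--handles, one for each arc in a system cutting $G$ into a disk, followed by handles of higher index.

In particular, $\pi_1(X_{\phi,\eta})$ is generated by $\pi_1(P)$ and two further loops $\beta,\beta'$. These are the segments $x_1=0$, $\theta_1=\theta_2=0$ in the first and second junctions, run from $x_2=0$ to $x_2=-1$. The first junction gives
\begin{equation}\label{eq:beta}
\beta m_1=m_1\beta,\qquad\beta^{-1}m_2\beta=(m_2')^{-1}.
\end{equation}

To describe the relations from $N$, let $p_1\in v$ and $p_2\in v'$ be the points with $\theta=0$. A path $\gamma$ in $G$ from $p_i$ to $p_k$, placed in the top face at $\theta=0$, defines an element $[\gamma]\in\pi_1(V)$. The path $\phi\gamma$ in $G'$, placed in the bottom face, defines an element $[\phi\gamma]$. The circle factor of the top face at either $p_i$ is $m_2$. So, with a suitable sign convention for $\eta$, the rectangle over $\gamma$ gives
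\begin{equation}\label{eq:neck}
[\gamma]\,m_2^{\eta(\gamma)}=\beta_i\,[\phi\gamma]\,\beta_k^{-1},\qquad\text{where }\beta_1=\beta,\ \beta_2=\beta'.
\end{equation}
These are all the relations that $N$ adds to $\pi_1(V)$.

\subsection{The fundamental group}

We now choose $\phi$. In $C^\circ$, write $\rho,\rho'$ for the near copies of the radial segments and $\hat\rho,\hat\rho'$ for the far copies. Let $c$ be the arc $\theta=0$ across the band of $G$ or $G'$, starting on $u$. Define paths starting at $p_1$ by
$$
\begin{array}{lll}
\text{in }G:&\ell=\hat\rho^{-1}\gamma_2^{-1}\rho\,u\,\rho^{-1}\gamma_2\,\hat\rho,&k=\hat\rho^{-1}\hat\rho',\\[2pt]
\text{in }G':&\ell'=\hat\rho^{-1}\gamma_0^{-1}\rho\,c\,(\hat\rho')^{-1}\hat\rho,&k'=\hat\rho^{-1}\gamma_1^{-1}\rho'.
\end{array}
$$

\begin{lemma}\label{lem:phi}
There are one-holed tori $S\subset G$ and $S'\subset G'$, each the complement in $C$ of an open disk containing all four removed disks, with the following property. For every $\psi\in\mathrm{SL}(H_1(C))$ we can choose $\phi$ so that, up to homotopy relative to endpoints,
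$$\phi(\ell^{\pm1})=\ell',\qquad\phi(k)=k',$$
and so that $\phi$ maps $S$ to $S'$ inducing $\psi$. The maps for different $\psi$ can be taken to differ by Dehn twists in $S$.
\end{lemma}

\begin{proof}
By~\eqref{eq:order}, the counterclockwise orders at the near and far centers are
$$(\rho,\gamma_0,\rho',\gamma_1,\gamma_2)\qquad\text{and}\qquad(\hat\rho,\gamma_1,\hat\rho',\gamma_2,\gamma_0).$$
After a small perturbation, $\ell$ is a simple loop and $k$ is a simple arc, and they meet only at $p_1$. The same holds for $\ell'$ and $k'$, because the pairs $\{\gamma_0,\rho\}$ and $\{\gamma_1,\rho'\}$ are not linked at the near center.

At the far center, $\hat\rho'$ precedes $\gamma_2$, while $\gamma_1$ precedes both $\hat\rho'$ and $\gamma_0$. So in both surfaces the arc leaves $p_1$ on the same side of both ends of the loop. Hence regular neighborhoods of $\partial G\cup\ell\cup k$ and $\partial G'\cup\ell'\cup k'$ are identified by an orientation-preserving map of the required kind.

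In each case, the part of this graph that lies in $C^\circ$, together with the four removed disks, is contained in a disk of $C$. Let $S$ and $S'$ be the complements of these disks. The loop $\ell$ is parallel to $u$, and $\ell'$ crosses the band once. So both loops are nonseparating in the complement of the one-holed torus. The arcs $k$ and $k'$ join distinct boundary circles. What remains after removing the neighborhood and the one-holed torus is therefore a pair of pants in both cases. Choose any map $S\to S'$ inducing $\psi$, and extend over the pair of pants.
\end{proof}

Let $\phi_0$ correspond to $\psi=1$. From now on, let $\phi$ correspond to a matrix $\psi$ of trace $1$, so that $\det(1-\psi)=1$.

\begin{proposition}\label{prop:solvable}
For every $\eta$, the group $\pi_1(X_{\phi,\eta})$ is solvable. It is generated by $g_0,g_1,g_2$ and a central element $m$. Moreover,
$$m_1=m_2=m,\qquad m_1'=m_2'=m^{-1},\qquad\beta'\in g_0\langle m\rangle,\qquad\beta\in g_2^{-1}\langle m\rangle.$$
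\end{proposition}

\begin{proof}
Put $m_3=g_2^{-1}m_2g_2$. By~\eqref{eq:transport} and~\eqref{eq:triangle},
$$m_3=(g_1g_2)^{-1}m_1(g_1g_2)=g_0m_1g_0^{-1}.$$
Conjugating the commuting pair $(m_1,m_2)$ by $g_0$ gives $(m_3,m_1)$. Conjugating it by $g_2^{-1}$ gives $(m_2,m_3)$. So $m_1,m_2,m_3$ commute pairwise.

We have $[\ell]=m_3$, $[k]=1$, $[\ell']=g_0^{-1}\beta'$, and $[k']=g_1^{-1}$. Set $y=g_0^{-1}\beta'$. Relation~\eqref{eq:neck}, applied to $\ell^{\pm1}$ and to $k$, gives
\begin{equation}\label{eq:two}
y=\beta^{-1}m_3^{\pm1}m_2^{\,p}\,\beta,\qquad\beta'=m_2^{-q}\,\beta\,g_1^{-1},
\end{equation}
where $p=\eta(\ell^{\pm1})$ and $q=\eta(k)$.

The elements $\beta,m_2,m_3$ commute with $m_1$, so $y$ does as well. Therefore
$$\beta'm_1(\beta')^{-1}=g_0m_1g_0^{-1}=m_3.$$
By the second relation in~\eqref{eq:two}, the left side equals $m_2^{-q}\beta m_2\beta^{-1}m_2^{q}$. Hence $\beta^{-1}m_3\beta=m_2$. Substituting this and~\eqref{eq:beta} in the first relation of~\eqref{eq:two} gives
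$$y=m_2^{\pm1}(m_2')^{-p}.$$

Next, $\beta=m_2^{q}g_0yg_1$ commutes with $m_1$, so
\begin{equation}\label{eq:last}
y\,(g_1m_1g_1^{-1})\,y^{-1}=g_0^{-1}m_1g_0.
\end{equation}
Since $g_1=g_0^{-1}g_2^{-1}$, we have $g_1m_1g_1^{-1}=g_0^{-1}m_2g_0$. This element commutes with
$$y=g_0^{-1}\,m_1^{\pm1}(m_1')^{-p}\,g_0$$
by~\eqref{eq:commute}. So~\eqref{eq:last} reads $g_0^{-1}m_2g_0=g_0^{-1}m_1g_0$, and thus $m_1=m_2$. Call this element $m$.

By~\eqref{eq:transport}, $m$ commutes with each $g_j$. By~\eqref{eq:beta} and~\eqref{eq:transport}, $m_2'=m_1'=m^{-1}$. Then $y\in\langle m\rangle$, which gives the stated forms of $\beta'$ and $\beta$. By Lemma~\ref{lem:P}, the $g_j$ and $m$ generate the group, and $m$ is central. The quotient by $\langle m\rangle$ is a quotient of $\pi_1(P)/\langle\!\langle m_1,m_1'\rangle\!\rangle=\pi_1(Z)$, which is solvable by Lemma~\ref{lem:Z}.
\end{proof}

Let $a_1,a_2$ be a basis of $H_1(S)$, and let $a_3=\rho\,c\,(\rho')^{-1}\subset G$. Together with $\ell$ and $k$, these form a basis of $H_1(G,\partial G)$. So the values of $\eta$ on these five classes can be chosen freely.

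\begin{lemma}\label{lem:homology}
Fix $\eta(\ell)$ and $\eta(k)$. There are integers $n_0,n_1,n_2$ with $\gcd(3,n_1,n_2)=1$ such that $H_1(X_{\phi,\eta})$ is generated by $m$, and $m$ is killed by
$$n(\eta)=n_0+n_1\eta(a_1)+n_2\eta(a_2)-3\eta(a_3).$$
\end{lemma}

\begin{proof}
Let $L\cong\Z^2$ be the abelian group generated by $g_0,g_1,g_2$ with the single relation $g_0+g_1+g_2=0$. By Proposition~\ref{prop:solvable}, $H_1(X_{\phi,\eta})$ is a quotient of $L\oplus\Z m$. Let $L_0\subset L$ be the subgroup of index three generated by the differences $g_i-g_j$. The theta graph identifies $L_0$ with $H_1(C)$.

For $i=1,2,3$, relation~\eqref{eq:neck} applied to $a_i$ has the form
$$r_i+(c_i+\eta(a_i))\,m=0,\qquad r_i\in L.$$
Here $r_i$ and $c_i$ do not depend on $\eta(a_1),\eta(a_2),\eta(a_3)$. For $i=1,2$ we have $r_i=(1-\psi)a_i$, so $r_1,r_2$ is a basis of $L_0$.

The curve $a_3$ represents $\beta$, which is $-g_2$ modulo $m$. The group $H_1(G')$ is generated by $\ell'$ and curves in $C^\circ$, and these represent elements of $L_0+\Z m$. Hence $r_3\notin L_0$. So the $r_i$ generate $L$, and $m$ generates $H_1(X_{\phi,\eta})$.

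Write $3r_3=n_1r_1+n_2r_2$. Since $r_3\notin L_0$, the integers $n_1,n_2$ are not both divisible by $3$. Eliminating the $r_i$ from the three relations gives $n(\eta)\,m=0$.
\end{proof}

\begin{proposition}\label{prop:spin}
There is a class $\eta$ for which $X_{\phi,\eta}$ is spin and simply connected.
\end{proposition}

\begin{proof}
The five round 2--handles are attached to $V$ along tori $S^1\times d_i\subset\partial V$. Here $d_i$ is the boundary of $[-1,0]\times\alpha_i$, and $\alpha_1,\dots,\alpha_5$ are arcs cutting $G$ into a disk. Let $\mu$ be the class of the circle factor, which is homologous to $m$. The $i$th round handle bounds the curve $d_i\pm\eta(\alpha_i)\mu$.

A spin structure on $V$ induces a $\Z/2$--valued quadratic form $\mathsf q$ on each of these tori. It vanishes exactly on those curves that carry the bounding spin structure. The spin structure extends over $X_{\phi,\eta}$ if and only if
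\begin{equation}\label{eq:spin}
\mathsf q(d_i)+\eta(\alpha_i)\bigl(\mathsf q(\mu)+1\bigr)=0\pmod 2\qquad(i=1,\dots,5).
\end{equation}

Restrict a spin structure of $Z$ to $P$. On each corner torus, both coordinate circles carry the bounding structure. So this spin structure extends over the two junctions, and hence over $V$. It has $\mathsf q(\mu)=0$. The values $\eta(\alpha_i)$ can be chosen freely, so~\eqref{eq:spin} holds for all $\eta$ in some residue class modulo $2$.

By Lemma~\ref{lem:homology}, even changes in $\eta(a_1),\eta(a_2),\eta(a_3)$ change $n(\eta)$ by an arbitrary even integer. So we can find $\eta$ such that $X_{\phi,\eta}$ is spin and $n(\eta)\in\{1,2\}$. Then $H_1(X_{\phi,\eta})$ is either trivial or $\Z/2$.

In the second case, twist the spin structure by the nonzero class of $H^1(X_{\phi,\eta};\Z/2)$. This class is nonzero on $m$. We get a spin structure on $V$ that satisfies~\eqref{eq:spin} and has $\mathsf q(\mu)=1$. For such a structure, condition~\eqref{eq:spin} does not involve $\eta$. So $X_{\phi,\eta'}$ is spin for every $\eta'$, and we choose $\eta'$ with $n(\eta')=1$.

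In either case we have a spin manifold with $H_1=0$. Its fundamental group is perfect, and it is solvable by Proposition~\ref{prop:solvable}. So it is trivial.
\end{proof}

\begin{reptheorem}{thm:example}
There is a closed symplectic 4--manifold that is homeomorphic, but not diffeomorphic, to $S^2\times S^2$.
\end{reptheorem}

\begin{proof}
Let $X=X_{\phi,\eta}$ be as in Proposition~\ref{prop:spin}. It is simply connected and spin, with $\chi(X)=4$. Its intersection form is therefore even and unimodular of rank two, hence hyperbolic. By Freedman's theorem~\cite{Freedman}, $X$ is homeomorphic to $S^2\times S^2$.

The manifold $X$ is obtained from $X_{\phi_0}$ by Luttinger surgeries. By (S4), it is enough to show that $X_{\phi_0}$ is neither rational nor ruled. We claim that $b_1(X_{\phi_0})>0$.

Consider the homomorphisms $\pi_1(V)\to\Q$ given by a class in $H^1(Z;\Q)$ together with arbitrary values on $\beta$ and $\beta'$. They form a space of dimension four. Such a homomorphism extends over $X_{\phi_0}$ if it respects~\eqref{eq:neck} for $a_1,a_2,a_3,\ell,k$. The conditions for $a_1$ and $a_2$ hold automatically, because $\psi=1$. Only three linear conditions remain, and the claim follows.

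A rational or ruled manifold with $b_1>0$ has $2\chi+3\sigma\leq0$. But $X_{\phi_0}$ has the same $\chi$ and $\sigma$ as $X$, so $2\chi+3\sigma=8$.
\end{proof}

Theorem~\ref{thm:main} follows by applying Theorem~\ref{thm:obstruction} to this manifold.

\section{Corollaries and Questions}\label{sec:coro}

A handle decomposition of our manifold $X$ has at least one handle of odd index. Since $\chi(X)=4$, it has at least six handles in all, whereas $S^2\times S^2$ needs only four.

\begin{corollary}
The minimal number of critical points of a Morse function is not a homeomorphism invariant of closed, simply connected, smooth 4--manifolds.
\end{corollary}

We now prove the statement about trisections.

\begin{repcorollary}{coro:trisections}
Let $X$ be a symplectic 4--manifold that is homeomorphic, but not diffeomorphic, to $S^2\times S^2$. In every $(g;k_1,k_2,k_3)$--trisection of $X$, at least two of the $k_i$ are positive. In particular $g\geq 4$, and $g\geq5$ if the trisection is balanced.
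\end{repcorollary}

\begin{proof}
If two of the $k_i$ vanish, relabel the sectors so that $k_1=k_3=0$. The associated handle decomposition~\cite{GK,MSZ} then has no 1--handles or 3--handles, contrary to Theorem~\ref{thm:obstruction}. The bounds on $g$ follow from $\chi(X)=2+g-k_1-k_2-k_3=4$.
\end{proof}

The classification in genus two~\cite{MZ} already gives $g\geq3$. Corollary~\ref{coro:trisections} shows further that no symplectic manifold homeomorphic to $S^2\times S^2$ contradicts Meier's conjecture, even in the unbalanced form stated by Aranda and Zupan~\cite{AZ}. Their theorem assumes that the trisection is weakly reducible, and we make no such assumption.

\begin{question}
What is the trisection genus of the manifold in Theorem~\ref{thm:main}?
\end{question}

The proof of Theorem~\ref{thm:obstruction} needs both halves of $X$ to be knot traces. If 3--handles are allowed, we still find the trace $W$, but we have no reason to expect its complement to induce an even functional.

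\begin{question}
Does the manifold in Theorem~\ref{thm:main} have a handle decomposition without 1--handles?
\end{question}

The argument also uses the even framings, which place a summand $B_s$ at the center of each mapping cone. Some restriction on the intersection form is necessary, since $E(1)_{2,3}$ is an exotic symplectic manifold with $b^+=1$ and a perfect Morse function~\cite{Akbulut}.

\begin{question}
What is the least $n$ for which an exotic symplectic $\mathbb{CP}^2\#n\CPb$ has a perfect Morse function?
\end{question}

\end{document}
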